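\documentclass[reqno,12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Q}{\mathbf{Q}}
\newcommand{\HH}{\mathcal{H}}
\newcommand{\JJ}{\mathcal{J}}
\newcommand{\EE}{\mathcal{E}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem{definition}[lemma]{Definition}
\newtheorem{remark}[lemma]{Remark}
\numberwithin{equation}{section}

\begin{document}

\title[Affine Fourier restriction in arbitrary codimensions]{Affine Fourier restriction and well-curvedness for manifolds of arbitrary codimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove Fourier restriction estimates on the sharp scaling line $q=p'D/d$ for all polynomial submanifolds, of any dimension $d$ and any codimension $n$, equipped with Gressman's affine measure. Here $D$ is the homogeneous dimension. The estimates hold for $q\geq 2\lceil D/d\rceil$, and the constants do not depend on the coefficients. For fixed $d$ and large $n$ they hold in an asymptotically optimal range. We apply them to three conjectures of Cao, Li, Miao and Pang. We prove that well-curvedness characterizes the best scaling line for smooth manifolds. We prove that it characterizes the best Stein--Tomas inequality for quadratic manifolds when $d$ divides $2n$, and a mixed-norm form of that inequality for all $d,n$. Finally, we disprove the restriction conjecture under the Christ--Mockenhaupt condition in every codimension $n\geq3$.
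\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{Affine restriction}

Let $d,n\geq1$ and $N=d+n$. The \emph{homogeneous dimension} $D$ is the least value of $|\beta_1|+\dots+|\beta_N|$ over all sets of $N$ distinct nonzero multi-indices in $d$ variables. Let $\mathcal B$ be the family of minimizing sets. There is an integer $\kappa\geq2$ such that each member of $\mathcal B$ consists of all multi-indices of orders $1,\dots,\kappa-1$ and some of order $\kappa$.

\begin{definition}
Let $\Gamma$ be a smooth map from an open subset of $\R^d$ to $\R^N$. For $M\in{\rm GL}(d,\R)$ put
\[
\Delta(\xi,M):=\max_{\{\beta_i\}\in\mathcal B}\Big|\det\Big(\partial_y^{\beta_i}\,\Gamma(\xi+My)\big|_{y=0}\Big)_{i=1}^N\Big|,\qquad
a_\Gamma(\xi):=\inf_{|\det M|=1}\Delta(\xi,M)^{d/D}.
\]
We call $\Gamma$ \emph{well-curved at $\xi$} if $a_\Gamma(\xi)>0$.
\end{definition}

These determinants are the components of the affine curvature tensor of Gressman \cite{Gr19}. Thus $a_\Gamma$ is, up to dimensional constants, the density of his affine measure. For $d=1$ this measure is affine arclength, and for $n=1$ it is affine surface measure. We study the operators
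\[
\EE_\Gamma f(x):=\int e^{ix\cdot\Gamma(\xi)}f(\xi)\,a_\Gamma(\xi)\,d\xi,\qquad
E_Uf(x):=\int_U e^{ix\cdot\Gamma(\xi)}f(\xi)\,d\xi .
\]
By Knapp's example, $E_U:L^p\to L^q$ requires $q\geq p'D/d$. Gressman's work shows that the affine measure is essentially the largest measure which can satisfy an extension estimate on the line
\begin{equation}\label{line}
q=p'D/d .
\end{equation}
The basic question is whether it does satisfy one.

\subsubsection{History of affine restriction}

For curves the answer is yes. Drury \cite{Dr85} obtained the full range for nondegenerate curves. Stovall \cite{St16}, following Dendrinos and Wright \cite{DW10}, obtained it uniformly for polynomial curves. For hypersurfaces, Oberlin \cite{Ob12} proved uniform estimates under multiplicity assumptions. For surfaces in $\R^3$ see also Carbery, Kenig and Ziesler \cite{CKZ13} and Li \cite{Li22}.

Much less is known when $d,n\geq2$. Most work concerns quadratic manifolds $\Gamma(\xi)=(\xi,\Q(\xi))$, where $\Q$ is an $n$-tuple of linearly independent quadratic forms. Then $D=d+2n$, and $a_\Gamma$ is constant. Christ \cite{Ch82} and Mockenhaupt \cite{Mo96} proved the $L^2$ estimate for $q>2D/d$ under the condition
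\begin{equation}\tag{CM}
\int_{\mathbb S^{n-1}}|\det\nabla^2(\theta\cdot\Q)|^{-\gamma}\,d\sigma(\theta)<\infty\qquad\text{for all }0<\gamma<n/d .
\end{equation}
This is equivalent to well-curvedness when $n=2$ \cite{DMV25}, but it is strictly stronger in general \cite{CLMP}. Sharp estimates are also known for particular families; see \cite{Ba02,BL04,dD20,DV26}. To our knowledge, it was not known that well-curvedness implies even one estimate on the line \eqref{line} with $q<\infty$.

\subsubsection{Main result on affine restriction}

\begin{theorem}\label{main}
Let $1<p<\infty$ and $q=p'D/d$. Assume one of the following:
\begin{enumerate}
\item[(a)] $q\geq2\lceil D/d\rceil$;
\item[(b)] $D\geq 6dN$ and $q>\big(\sqrt{D/d}+\sqrt N\big)^2$.
\end{enumerate}
Then every polynomial map $\Gamma:\R^d\to\R^N$ satisfies
\begin{equation}\label{mainest}
\|\EE_\Gamma f\|_{L^q(\R^N)}\leq C\|f\|_{L^p(\R^d,\,a_\Gamma d\xi)},
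\end{equation}
where $C$ depends only on $d$, $n$, $q$ and $\deg\Gamma$.
\end{theorem}

\begin{remark}
The theorem contains the endpoint Stein--Tomas inequality, $p=2$ and $q=2D/d$, whenever $d$ divides $D$ or $D\geq6dN$. In all other cases the threshold in {\rm(a)} exceeds $2D/d$ by less than $2$.

No nontrivial extension estimate holds for $q<D/d+1$ \cite[Proposition 7.13]{CLMP}. For fixed $d$ we have $D/N\to\infty$ as $n\to\infty$. So {\rm(b)} applies for all large $n$, and its threshold $(1+o(1))D/d$ is asymptotically optimal.
\end{remark}

\subsection{Three conjectures on nondegeneracy conditions}

Cao, Li, Miao and Pang \cite{CLMP} compared the known nondegeneracy conditions in higher codimension, and made three conjectures about their role in restriction theory.

\subsubsection{The scaling line}

Conjecture 7.16 of \cite{CLMP} says that the oblique side of the region of admissible $(1/p,1/q)$ lies on \eqref{line} exactly for well-curved manifolds. We prove this.

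\begin{theorem}\label{smooth}
Let $\Gamma$ be smooth near $\xi_0$, and let $1<p\leq\infty$.
\begin{enumerate}
\item If $a_\Gamma(\xi_0)>0$, then $\xi_0$ has a neighborhood $U$ such that $E_U:L^p\to L^q(\R^N)$ whenever $q>p'D/d$ and $q>2\lceil D/d\rceil$. The last condition may be replaced by {\rm(b)}.
\item If $a_\Gamma(\xi_0)=0$, then there is $c>0$ such that, for every neighborhood $U$ of $\xi_0$, the bound $E_U:L^p\to L^q(\R^N)$ implies $q\geq p'(D/d+c)$.
\end{enumerate}
\end{theorem}

\subsubsection{The best Stein--Tomas inequality}

Conjecture 1.15 of \cite{CLMP} says that $\Q$ is well-curved if and only if $E_{[0,1]^d}:L^2\to L^q$ for all $q>2D/d$. The necessity of well-curvedness, and the case $n=2$, are proved there. Write points of $\R^N$ as $(x,t)\in\R^d\times\R^n$.

\begin{theorem}\label{quad}
Let $\Gamma(\xi)=(\xi,\Q(\xi))$ be a quadratic manifold.
\begin{enumerate}
\item If $d$ divides $2n$, then the conjecture holds. Moreover, every well-curved $\Q$ then satisfies the endpoint estimate $E_{\R^d}:L^2\to L^{2(d+2n)/d}$.
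\item For all $d$ and $n$, the tuple $\Q$ is well-curved if and only if
\begin{equation}\label{mixed}
\|E_{\R^d}f\|_{L^{2q}_tL^q_x}\lesssim\|f\|_{L^2(\R^d)},\qquad q=\frac{2(d+n)}d .
\end{equation}
\end{enumerate}
\end{theorem}

\subsubsection{The restriction conjecture under {\rm(CM)}}

Conjecture 7.20 of \cite{CLMP}, which develops a hypothesis of Mockenhaupt \cite{Mo96}, predicts that {\rm(CM)} with $d\geq n$ implies $E_{[0,1]^d}:L^\infty\to L^q$ for $q>2+2n/d$. This is false, even for manifolds with the best possible Fourier decay.

\begin{theorem}\label{counter}
Let $n\geq3$ and $d=2^{n-1}$. There is $\Q$ such that $\theta\cdot\Q$ is nondegenerate for every $\theta\neq0$, so that {\rm(CM)} holds, but $E_{[0,1]^d}:L^\infty\to L^q$ fails for all $q<2+4(n-1)/d$.
\end{theorem}

\subsubsection{Proof strategy for Theorem \ref{main}}

As in the classical work on curves \cite{Ch85}, we view $(\EE_\Gamma f)^k$ as the Fourier transform of a pushforward under $\Gamma(\xi_1)+\dots+\Gamma(\xi_k)$. The fibers of this map have positive dimension, and we need an affine-invariant way to integrate over them.

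We obtain one by applying Guth's visibility theorem \cite{Gu10} to the density $|f|^pa_\Gamma$ on the frequency side. This attaches a convex body to each frequency, and products of these bodies control all the fibers at once. Passing to polar bodies then bounds $\|\EE_\Gamma f\|_{2k}^{2}$ by the $L^k$ norm of a weighted average of thickened normal planes. A second use of Guth's theorem, in physical space, reduces the latter to a bound for total curvature.

Several ingredients are borrowed. Averaging B\'ezout's theorem over translations is due to Zhang \cite{Zh18}. The case $k=1$ of Proposition \ref{vis} and the duality argument in Proposition \ref{plane} come from Gressman's testing theorem \cite{Gr22}. The vector fields in Proposition \ref{curv} follow a construction in \cite{Gr19}. Estimates closely related to Proposition \ref{plane} appear in \cite{DMV25,Gr24}. The main new step is the reduction of restriction to that estimate through the product form of Proposition \ref{vis}.

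\medskip
\noindent\textbf{Outline of the paper.} Section \ref{prelim} lists the tools we quote. Section \ref{geom} proves three geometric estimates. Theorem \ref{main} is proved in Section \ref{proofmain}, Theorems \ref{smooth} and \ref{quad} in Section \ref{proofcor}, and Theorem \ref{counter} in Section \ref{proofcounter}.

\medskip
\noindent\textbf{Notations.} We abbreviate $a_\Gamma$ to $a$. A \emph{body} is a compact convex set with nonempty interior which is symmetric about the origin. The polar of $K$ is $K^\circ$, and $|K|$ is its Lebesgue measure. For a matrix $A$, let $\JJ A$ be the Euclidean norm of the vector of its maximal minors. The pushforward of $F\,d\xi$ under $\Phi$ is $\Phi_*F$. In Sections \ref{geom} and \ref{proofmain}, implicit constants depend only on dimensions, degrees and exponents.

\section{Preliminaries}\label{prelim}

\subsection{Convex bodies}

For a body $K$ and a surjective linear map $A$, John's theorem gives
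\begin{equation}\label{john}
|K|\,|K^\circ|\sim1,\qquad |K|\,\JJ A\sim|K\cap\ker A|\,|AK|.
\end{equation}
The section is measured inside $\ker A$, with $|\{0\}|=1$ if $\ker A=\{0\}$.

Suppose that a measure $\nu$ defines a norm $\|v\|=\int|v\cdot\omega|\,d\nu(\omega)$ on $\R^j$. The polar of the unit ball is a zonoid. The volume formula for zonoids and \eqref{john} give
\begin{equation}\label{zonoid}
|\{v:\|v\|\leq1\}|^{-1}\sim\int|\det(\omega_1,\dots,\omega_j)|\,d\nu(\omega_1)\cdots d\nu(\omega_j).
\end{equation}

\subsection{The affine density}

As an infimum of continuous functions, $a$ is upper semicontinuous and locally bounded. For a linear map $L$ of $\R^N$,
\begin{equation}\label{affine}
a_{L\Gamma}=|\det L|^{d/D}a_\Gamma .
\end{equation}
By \cite[Lemma 2]{Gr19}, $a_\Gamma(\xi)$ is comparable to a continuous function of the $\kappa$-jet of $\Gamma$ at $\xi$. We use this last fact only for Theorem \ref{smooth}.

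\subsection{Polynomials}

We use B\'ezout's theorem in the following form. A square polynomial system has at most as many nondegenerate real solutions as the product of its degrees.

For a polynomial $P$ on $\R^m$, let $H_P=\{P=0,\ \nabla P\neq0\}$, with unit normal $\nu_P$. The next statement is the mollified form of Guth's theorem.

\begin{theorem}[\cite{Gu10}; {\cite[Theorem 3]{CV13}}]\label{guth}
Let $G$ be a finitely supported function from the lattice unit cubes of $\R^m$ to the nonnegative integers. There is a probability measure $\varsigma$ on the polynomials of degree at most $C_m(\sum_IG(I))^{1/m}$ such that, for every cube $I$,
\[
\Big|\Big\{v:\ |v|\leq1,\ \int\!\!\int_{H_P\cap I}|v\cdot\nu_P|\,d\HH^{m-1}\,d\varsigma(P)\leq1\Big\}\Big|\leq \frac{C_m}{G(I)} .
\]
\end{theorem}

In these references $\varsigma$ is uniform on a small cap in the unit sphere of polynomials. By Sard's theorem, $H_P$ is then the whole zero set of almost every $P$.

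\section{Uniform geometric estimates}\label{geom}

\subsection{Visibility on product spaces}

\begin{proposition}\label{vis}
Let $\psi\geq0$ be a bounded, compactly supported, upper semicontinuous function on $\R^m$ with $\int\psi=1$. There is a measurable family of bodies $Z(\xi)\subset\R^m$, defined where $\psi(\xi)>0$ and satisfying $|Z(\xi)|=1/\psi(\xi)$, with the following property.

Let $k\geq1$, and let $\Phi:(\R^m)^k\to\R^l$ be a polynomial map with $l\leq km$. For $\vec\xi=(\xi_1,\dots,\xi_k)$ put
\[
\Psi(\vec\xi\,)=\prod_{i=1}^k\psi(\xi_i),\qquad
\mathbf Z(\vec\xi\,)=Z(\xi_1)\times\dots\times Z(\xi_k),\qquad
J(\vec\xi\,)=\big|d\Phi(\vec\xi\,)\,\mathbf Z(\vec\xi\,)\big| .
\]
If $1<r<\infty$ and $F\in L^1$ vanishes where $\Psi$ vanishes, then
\begin{equation}\label{push}
\|\Phi_*F\|_{L^r(\R^l)}^r\lesssim\int_{\{F\neq0\}}|F|^r(\Psi J)^{1-r}\,d\vec\xi .
\end{equation}
In particular, $\Phi_*F$ is absolutely continuous when the right side is finite.
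\end{proposition}

\begin{proof}
\emph{Step 1: the bodies.} By upper semicontinuity, we can choose $\delta>0$ such that $\sum_I\delta^m\sup_I\psi\leq2$, where $I$ runs over the closed lattice $\delta$-cubes. Put
\[
G(I)=\lceil(\Lambda\delta)^m\sup\nolimits_I\psi\rceil .
\]
Take $\Lambda$ so large that $\sum G(I)\leq3\Lambda^m$ and at most $\Lambda$ cubes have $G(I)\neq0$.

Apply Theorem \ref{guth} at scale $\delta$. For each cube with $G(I)\neq0$, add to $\varsigma$ unit masses at linear polynomials defining the $m$ coordinate hyperplanes through its center. We obtain a finite measure $\varsigma$ with
\begin{equation}\label{degree}
\int\deg P\,d\varsigma(P)\lesssim\Lambda .
\end{equation}
When $G(I)\neq0$, the quantity
\[
V_I(v)=\delta^{1-m}\int\!\!\int_{H_P\cap I}|v\cdot\nu_P|\,d\HH^{m-1}\,d\varsigma(P)
\]
is at least $|v|$. Hence $|\{V_I\leq1\}|\lesssim1/G(I)$. Define
\[
\|v\|_\xi=\frac1{\Lambda\delta^m}\int\!\!\int_{H_P\cap(\xi+[-\delta,\delta]^m)}|v\cdot\nu_P|\,d\HH^{m-1}\,d\varsigma(P).
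\]
If $\xi\in I$ and $\psi(\xi)>0$, then $\|v\|_\xi\geq(\Lambda\delta)^{-1}V_I(v)$. So the unit ball of this norm has volume $\lesssim(\Lambda\delta)^m/G(I)\leq1/\psi(\xi)$. Let $Z(\xi)$ be its dilate of volume exactly $1/\psi(\xi)$. Then $Z(\xi)\supset\{\|v\|_\xi\leq c\}$ for a constant $c>0$.

\emph{Step 2: the fibers.} Fix $\zeta\in\R^l$. Let $S=\{\Phi=\zeta,\ \JJ d\Phi\neq0\}$, a manifold of dimension $j=km-l$. We claim that
\begin{equation}\label{fiber}
\int_{S\cap\{\Psi>0\}}\frac{d\HH^j(\vec\xi\,)}{|\mathbf Z(\vec\xi\,)\cap T_{\vec\xi}S|}\lesssim1 .
\end{equation}
For $j=0$ this is B\'ezout's theorem, so let $j\geq1$. Let $\pi_i$ be the projection onto the $i$th factor, and let $e_1,\dots,e_j$ be an orthonormal basis of $T_{\vec\xi}S$.

Apply \eqref{zonoid} to the norm $\sum_i\|\pi_iv\|_{\xi_i}$ on $T_{\vec\xi}S$. Up to a constant, the left side of \eqref{fiber} is at most the sum over $(i_1,\dots,i_j)\in\{1,\dots,k\}^j$ of
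\begin{equation}\label{transl}
(\Lambda\delta^m)^{-j}\int\bigg[\int_S\int\Big|\det\big(\nu_{P_\alpha}(h_\alpha)\cdot\pi_{i_\alpha}e_\gamma\big)_{\alpha,\gamma=1}^j\Big|\,dh\,d\HH^j(\vec\xi\,)\bigg]\prod_{\alpha=1}^jd\varsigma(P_\alpha).
\end{equation}
Here $h_\alpha$ ranges over $H_{P_\alpha}\cap(\xi_{i_\alpha}+[-\delta,\delta]^m)$, and $dh$ is the product of the surface measures.

The absolute determinant in \eqref{transl} is the Jacobian of the map
\[
S\times H_{P_1}\times\dots\times H_{P_j}\to\R^{mj},\qquad(\vec\xi,h)\mapsto(\xi_{i_\alpha}-h_\alpha)_{\alpha=1}^j .
\]
A regular preimage of $(\tau_\alpha)$ corresponds to a nondegenerate solution of the $km$ equations
\[
\Phi(\vec\xi\,)=\zeta,\qquad P_\alpha(\xi_{i_\alpha}-\tau_\alpha)=0\quad(1\leq\alpha\leq j).
\]
There are $\lesssim\prod_\alpha\deg P_\alpha$ such solutions, and only $\tau_\alpha\in[-\delta,\delta]^m$ occur. By the area formula, the bracket in \eqref{transl} is $\lesssim\delta^{mj}\prod_\alpha\deg P_\alpha$. Now \eqref{degree} gives \eqref{fiber}.

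\emph{Step 3: duality.} Where $\JJ d\Phi=0$ we have $J=0$. Elsewhere \eqref{john} gives $\Psi J/\JJ d\Phi\sim|\mathbf Z\cap\ker d\Phi|^{-1}$. The coarea formula and \eqref{fiber} therefore yield
\[
\int (g\circ\Phi)\,\Psi J\,d\vec\xi\lesssim\int g\qquad\text{for all }g\geq0 .
\]
By H\"older's inequality, every $g\in C_c(\R^l)$ satisfies
\[
\Big|\int(g\circ\Phi)F\Big|\lesssim\|g\|_{r'}\Big(\int_{\{F\neq0\}}|F|^r(\Psi J)^{1-r}\Big)^{1/r}.
\]
This proves \eqref{push}.
\end{proof}

\subsection{Total curvature}

Until the end of Section \ref{proofmain}, $\Gamma$ is a polynomial map. For hypersurfaces, the next proposition is the familiar bound for the integral of the absolute Gaussian curvature.

\begin{proposition}\label{curv}
Every body $B\subset\R^N$ satisfies
\begin{equation}\label{curvest}
\int_{\{a>0\}}a(\xi)^{\frac D{D-N}}\,|d\Gamma(\xi)^TB|^{-\frac N{D-N}}\,d\xi\lesssim|B|^{-\frac d{D-N}} .
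\end{equation}
\end{proposition}

\begin{proof}
By John's theorem we may assume that $B$ is the image of the unit ball under a linear map $L^T$. Replacing $\Gamma$ by $L\Gamma$ and using \eqref{affine}, we may assume that $B$ is the unit ball. Then $|d\Gamma^TB|\sim\JJ d\Gamma$, which is nonzero where $a>0$. It suffices to integrate over $\{a>0\}\cap[-R,R]^d$, with a bound independent of $R$.

\emph{Step 1: adapted coordinates.} Split this set according to which $d\times d$ minor of $d\Gamma$ is largest. On each piece, let $y^{(0)}$ consist of the corresponding $d$ components of $\Gamma$. Let $X^{(0)}_1,\dots,X^{(0)}_d$ be the vector fields dual to $dy^{(0)}$. Cramer's rule gives $|X_i^{(0)}\Gamma_l|\leq1$ on the piece. Let $F_1$ be the map whose components are all the $X_i^{(0)}\Gamma_l$ and $\xi_1/R,\dots,\xi_d/R$.

Given $F_j$ with $1\leq j\leq\kappa-1$, split again according to the largest $d\times d$ minor of $dF_j$, which is nonzero. Let $y^{(j)}$ be the corresponding components of $F_j$, with dual fields $X^{(j)}_i$. Put
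\[
F_{j+1}=(F_j,\,X_1^{(j)}F_j,\dots,X_d^{(j)}F_j).
\]
By Cramer's rule, all components of $F_{j+1}$ are bounded by $1$ on the new piece.

We end with $O(1)$ pieces. Fix one and call it $\Omega$. The functions constructed above are rational of bounded degree, with denominators that do not vanish on $\Omega$. Put
\[
S=|\det dy^{(0)}|\leq\JJ d\Gamma,\qquad T=|\det dy^{(\kappa-1)}| .
\]
The map $y^{(\kappa-1)}$ sends $\Omega$ into $[-1,1]^d$, with bounded multiplicity by B\'ezout's theorem. Hence $\int_\Omega T\lesssim1$. It remains to prove the pointwise estimate
\begin{equation}\label{pointwise}
a^D\lesssim S^NT^{D-N}\quad\text{on }\Omega,
\end{equation}
since this bounds the integrand in \eqref{curvest} by a multiple of $T$.

\emph{Step 2: derivatives modulo lower order terms.} Fix $\xi\in\Omega$. Let $V_j$ be the span of the derivatives of $\Gamma$ at $\xi$ of orders $1,\dots,j$, with $V_0=\{0\}$. Define two Euclidean norms on $\R^d$ by
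\[
\|v\|_0=|dy^{(0)}(\xi)v|,\qquad\|v\|_1=|dy^{(\kappa-1)}(\xi)v| .
\]
For $0\leq j\leq\kappa-1$, the coordinates of $X^{(j)}_{i_j}\cdots X^{(0)}_{i_0}\Gamma(\xi)$ are components of $F_{j+1}$, so they are bounded by $1$. Modulo $V_j$, this vector equals $d^{j+1}\Gamma(\xi)(X^{(0)}_{i_0},\dots,X^{(j)}_{i_j})$.

For $1\leq j\leq\kappa-1$, the components of $y^{(j)}$ are among those of $F_{\kappa-1}$. Hence each $X_i^{(\kappa-1)}$ is a combination of the $X_l^{(j)}$ with coefficients at most $1$ in absolute value. By multilinearity,
\begin{equation}\label{modlower}
\operatorname{dist}\big(d^{j}\Gamma(\xi)(v_1,\dots,v_j),V_{j-1}\big)\lesssim\|v_1\|_0\|v_2\|_1\cdots\|v_j\|_1,\qquad1\leq j\leq\kappa .
\end{equation}

\emph{Step 3: a balanced frame.} Choose $M$ with $|\det M|=1$ whose columns $e_i$ are orthogonal for both norms. Put $s_i=\|e_i\|_0$ and $t_i=\|e_i\|_1$. Then $\prod s_i=S$ and $\prod t_i=T$. Rescaling the columns without changing the determinant, we may arrange that
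\begin{equation}\label{balance}
s_it_i^{\kappa-1}=(ST^{\kappa-1})^{1/d}\quad\text{for every }i .
\end{equation}

Let $|\beta|=j\leq\kappa$, and let $w_\beta=\partial_y^\beta\Gamma(\xi+My)|_{y=0}$. Since $d^j\Gamma$ is symmetric, any of its $j$ arguments may be placed first in \eqref{modlower}. The geometric mean of the resulting bounds is
\[
\operatorname{dist}(w_\beta,V_{j-1})\lesssim\prod_{i=1}^d\big(s_it_i^{j-1}\big)^{\beta_i/j}.
\]
For $j=\kappa$, the right side equals $(ST^{j-1})^{1/d}$ by \eqref{balance}. For $j<\kappa$, its geometric mean over all $\beta$ of order $j$ equals $(ST^{j-1})^{1/d}$ by symmetry.

A set $\{\beta_i\}\in\mathcal B$ contains every nonzero multi-index of order less than $\kappa$. List its members by increasing order. Then the columns preceding $w_{\beta_i}$ span a space containing $V_{|\beta_i|-1}$. Therefore
\[
|\det(w_{\beta_1},\dots,w_{\beta_N})|\leq\prod_{i=1}^N\operatorname{dist}(w_{\beta_i},V_{|\beta_i|-1})\lesssim S^{N/d}T^{(D-N)/d}.
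\]
Since $a^D\leq\Delta(\xi,M)^d$, this proves \eqref{pointwise}.
\end{proof}

\subsection{Averages over normal planes}

\begin{proposition}\label{plane}
Every measurable $g\geq0$ on $\R^d\times\R^d$ satisfies
\[
\Big\|\int g\big(\xi,d\Gamma(\xi)^Tx\big)\,a(\xi)\,d\xi\Big\|_{L^{D/d}_x(\R^N)}\lesssim\|g\|_{L^{D/N}(\R^{2d})} .
\]
\end{proposition}

\begin{proof}
Let $\rho=D/(D-d)$ and $r=D/(D-N)$ be the exponents dual to $D/d$ and $D/N$. By duality, it suffices to show that
\begin{equation}\label{dual}
\int_{\{a>0\}} a(\xi)^r\,\big\|(d\Gamma(\xi)^T)_*h\big\|_{L^r(\R^d)}^r\,d\xi\lesssim1
\end{equation}
for nonnegative $h\in C_c(\R^N)$ with $\|h\|_\rho=1$.

Apply Proposition \ref{vis} on $\R^N$ with $\psi=h^\rho$. The bodies $Z(x)$ do not depend on $\xi$. By \eqref{push} with $k=1$ and $\Phi=d\Gamma(\xi)^T$, the left side of \eqref{dual} is
\[
\lesssim\int_{\{h>0\}} h(x)^r\psi(x)^{-\frac N{D-N}}\int_{\{a>0\}} a(\xi)^{\frac D{D-N}}|d\Gamma(\xi)^TZ(x)|^{-\frac N{D-N}}\,d\xi\,dx .
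\]
By Proposition \ref{curv}, the inner integral is $\lesssim\psi(x)^{d/(D-N)}$. The total power of $h$ is then $(D-n\rho)/(D-N)=\rho$. This gives \eqref{dual}.
\end{proof}

\section{The proof of Theorem \ref{main}}\label{proofmain}

In both parts we apply Proposition \ref{vis} on $\R^d$ with
\[
\Phi(\vec\xi\,)=\Gamma(\xi_1)+\dots+\Gamma(\xi_k),\qquad F(\vec\xi\,)=\prod_{i=1}^kf(\xi_i)a(\xi_i).
\]
Then $(\EE_\Gamma f)^k$ is the inverse Fourier transform of $\Phi_*F$, up to normalization. If we put $C(\xi)=d\Gamma(\xi)Z(\xi)\subset\R^N$, then
\[
J(\vec\xi\,)=|C(\xi_1)+\dots+C(\xi_k)| .
\]

\subsection{Even exponents}

We prove (a). Let $k=\lceil D/d\rceil$. By interpolation with the trivial $L^1\to L^\infty$ bound, it suffices to treat $q=2k$. Put
\[
\theta=\frac D{dk}=\frac2{p'}\in(0,1],\qquad\text{so that}\qquad p(1-\theta)=2-p .
\]
By density we may take $f\in C_c(\R^d)$ with $\int|f|^pa=1$. Let $\psi=|f|^pa$.

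The polar of $\sum_iC(\xi_i)$ lies between $\frac1k\bigcap_iC(\xi_i)^\circ$ and $\bigcap_iC(\xi_i)^\circ$. Moreover, $x\in C(\xi)^\circ$ if and only if $d\Gamma(\xi)^Tx\in Z(\xi)^\circ$. Let $g$ be the indicator function of
\[
\{(\xi,y):\psi(\xi)>0,\ y\in Z(\xi)^\circ\}.
\]
Where $\Psi>0$, \eqref{john} gives
\[
\frac1{J(\vec\xi\,)}\sim\int_{\R^N}\prod_{i=1}^kg\big(\xi_i,d\Gamma(\xi_i)^Tx\big)\,dx .
\]
Both sides are infinite when $J=0$.

Now use Plancherel's theorem, \eqref{push} with $r=2$, and Tonelli's theorem. Since $|fa|^2/\psi=|f|^{2-p}a$, we obtain
\begin{equation}\label{key}
\|\EE_\Gamma f\|_{2k}^{2k}\lesssim\int_{\R^N}\Big(\int|f(\xi)|^{2-p}\,g\big(\xi,d\Gamma(\xi)^Tx\big)\,a(\xi)\,d\xi\Big)^k dx .
\end{equation}
The inner integrand equals $\psi^{1-\theta}(ga)^\theta$, and $\int\psi=1$. By H\"older's inequality and Proposition \ref{plane},
\[
\|\EE_\Gamma f\|_{2k}^{2k}\lesssim\int_{\R^N}\Big(\int g\big(\xi,d\Gamma(\xi)^Tx\big)\,a(\xi)\,d\xi\Big)^{D/d}dx\lesssim\Big(\int_{\{\psi>0\}}|Z(\xi)^\circ|\,d\xi\Big)^{N/d}.
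\]
Finally $|Z(\xi)^\circ|\sim\psi(\xi)$, so the right side is $\sim1$. This proves (a).

\subsection{Beyond the Stein--Tomas exponent}

We prove (b). Put
\[
b=\frac{D-N}d,\qquad l=\lceil\sqrt{Nb}\,\rceil,\qquad k=N+l .
\]
The hypothesis gives $b\geq5N$, and hence $l\leq b$. Since $b+1\leq D/d$,
\[
k(1+b/l)\leq N+b+2\sqrt{Nb}+1\leq\big(\sqrt{D/d}+\sqrt N\big)^2<q .
\]
Thus $\tau:=k/(q-k)$ satisfies $0<\tau<l/b\leq1$.

We first prove the restricted estimate
\begin{equation}\label{restricted}
\|\EE_\Gamma f\|_q\lesssim\Big(\int_\Omega a\Big)^{1/p}\qquad\text{whenever }|f|\leq\chi_\Omega .
\end{equation}
By inner regularity we may assume that $\Omega$ is compact. By \eqref{line} and \eqref{affine}, the estimate is invariant under $\Gamma\mapsto\lambda\Gamma$. So we may assume that $\psi=a\chi_\Omega$ has integral $1$. Let $\mathbb P$ denote probability when $\xi,\xi_1,\dots,\xi_k$ are independent with density $\psi$.

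Let $K\subset\R^N$ be a body. If $C(\xi)\subset K$, then $d\Gamma(\xi)^TK^\circ\subset Z(\xi)^\circ$, and so $|d\Gamma(\xi)^TK^\circ|\lesssim a(\xi)$. At such $\xi$, the integrand of \eqref{curvest} with $B=K^\circ$ is $\gtrsim a(\xi)$. Therefore
\begin{equation}\label{nonconc}
\mathbb P\big(C(\xi)\subset K\big)\lesssim|K|^{1/b}.
\end{equation}
By a limiting argument, this also holds when $K$ has empty interior.

Given $\vec\xi$, choose from $\bigcup_iC(\xi_i)$ a basis of its span which generates a parallelepiped of maximal volume. The basis vectors come from sets $C(\xi_i)$ with $i$ in some $I\subset\{1,\dots,k\}$ of size $N$. By Cramer's rule, every $C(\xi_j)$ lies in
\[
K_I=N\sum_{i\in I}C(\xi_i),\qquad\text{and}\qquad|K_I|\leq N^NJ(\vec\xi\,).
\]
For each fixed $I$, condition on $(\xi_i)_{i\in I}$ and apply \eqref{nonconc} to the other $l$ variables. Summing over $I$, we find $\mathbb P(J\leq\delta)\lesssim\delta^{l/b}$ for all $\delta>0$. Since $\tau<l/b$, it follows that $\int\Psi J^{-\tau}\lesssim1$.

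We have $|F|\leq\Psi$, so \eqref{push} gives $\|\Phi_*F\|_{1+\tau}\lesssim1$. The exponent dual to $1+\tau$ is $q/k$. Hence the Hausdorff--Young inequality proves \eqref{restricted}.

The range in (b) is open. In it $q>D/d+1$, which means $p<q$. Marcinkiewicz interpolation therefore upgrades \eqref{restricted} to \eqref{mainest}. \qed

\section{The proofs of Theorems \ref{smooth} and \ref{quad}}\label{proofcor}

\subsection{Well-curved smooth manifolds}

We prove Theorem \ref{smooth}(1). Take balls $U\Subset U'$ centered at $\xi_0$ with $a>0$ on $\overline{U'}$. Given the exponents in the theorem, we may decrease both of them to a pair $(p,q)$ covered by Theorem \ref{main}, with $q$ strictly smaller than before. So it suffices to fix such a pair and prove $E_U:L^p\to L^{q_1}$ for all $q_1>q$. Note that $q\geq\max(p,p')$.

\emph{Step 1: a local estimate.} We claim that for all $\epsilon>0$ and $R\geq1$,
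\begin{equation}\label{local}
\|E_{U'}f\|_{L^q(B(0,R))}\lesssim_\epsilon R^{d\epsilon}\|f\|_p .
\end{equation}
We may take $R$ large. Split $U'$ into $O(R^{d\epsilon})$ pieces of diameter at most $R^{-\epsilon}$. On each piece, let $\Gamma_0$ be the Taylor polynomial of $\Gamma$ of degree $\max(\kappa,\lceil1/\epsilon\rceil)$ at a point of the piece. There $|\Gamma-\Gamma_0|\lesssim_\epsilon R^{-1}$. The $\kappa$-jets of $\Gamma$ and $\Gamma_0$ are uniformly close on the piece, so $a_{\Gamma_0}\sim1$ there.

Expand $e^{ix\cdot(\Gamma-\Gamma_0)}$ as a power series in $x/R$ and $R(\Gamma-\Gamma_0)$. Apply Theorem \ref{main} for $\Gamma_0$ to each term. Summing over the terms and the pieces gives \eqref{local}.

\emph{Step 2: sparse balls.} We remove the loss by the method of Tao \cite{Ta99}. We give the details because we need $p<2$ as well. Let $f$ be supported in $U$ with $\|f\|_p=1$, and put $u=E_Uf$. Call the balls $B(x_i,R)$, $1\leq i\leq m$, \emph{sparse} if their centers are $(mR)^A$-separated. Here $A$ is a large constant.

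Let $r=c(mR)^{-N-2}$ with $c$ small, and let $\phi_r$ be a mollifier at scale $r$. Fix $\chi\in C_c^\infty(U')$ equal to $1$ on $U$. Put
\[
T_if=\phi_r*(e^{ix_i\cdot\Gamma}\chi f).
\]
For $|x|\leq R$ we have $u(x_i+x)=E_{U'}T_if(x)+O(rR)$.

The derivatives of $\Gamma$ of order at most $\kappa$ span $\R^N$ at each point of $\overline{U'}$. By the van der Corput estimate \cite[Chapter VIII]{St93}, the kernel of $T_iT_j^*$ is $O(r^{-2d-1}|x_i-x_j|^{-1/\kappa})$. If $A$ is large, then $\|T_iT_j^*\|_{2\to2}\lesssim1/m$ for $i\neq j$.

Hence $f\mapsto(T_if)_i$ is bounded from $L^2$ to $\ell^2L^2$. It is also bounded from $L^1$ to $\ell^\infty L^1$ and from $L^\infty$ to $\ell^\infty L^\infty$. Interpolation and $q\geq\max(p,p')$ give $\sum_i\|T_if\|_p^q\lesssim1$. So \eqref{local} implies
\begin{equation}\label{sparse}
\|u\|_{L^q(\bigcup_iB(x_i,R))}\lesssim_\epsilon R^{d\epsilon}.
\end{equation}

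\emph{Step 3: level sets.} Let $X$ be a finite union of lattice unit cubes, and let $H\geq1$ be an integer. By \cite[Lemma 3.3]{Ta99}, $X$ can be covered by $O(H|X|^{1/H})$ sparse families whose radii are $\lesssim|X|^{O_{A,H}(1)}$. Taking $H$ large and then $\epsilon$ small in \eqref{sparse}, we get $\int_X|u|^q\lesssim_\eta|X|^\eta$ for every $\eta>0$.

The same bound holds for all lattice translates of $X$. Also $u=u*\varphi$ for a fixed Schwartz function $\varphi$. Thus $\sum_{I\subset X}\sup_I|u|^q\lesssim_\eta|X|^\eta$, where $I$ runs over the cubes of $X$. It follows that
\[
|\{|u|>\lambda\}|\lesssim_\eta\lambda^{-q/(1-\eta)} .
\]
Since $\|u\|_\infty\lesssim1$, we conclude that $\|u\|_{q_1}\lesssim1$ for all $q_1>q$.

\subsection{Necessity of well-curvedness}

We prove Theorem \ref{smooth}(2). The function
\[
L\mapsto\min\{\Delta(\xi_0,M):|\det M|=1,\ \|M\|\leq L\}
\]
is semialgebraic and tends to $0$ as $L\to\infty$. It is therefore $O(L^{-c_0})$ for some $c_0\in(0,1]$. For large $L$, let $M$ be a minimizer. Put
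\[
\eta=L^{-D-2},\qquad\Theta=\xi_0+\eta M[-1,1]^d\subset U .
\]

Let $K$ be the symmetric convex hull of $\Gamma(\Theta)-\Gamma(\xi_0)$. Its volume is comparable to the largest determinant of $N$ vectors from $\Gamma(\Theta)-\Gamma(\xi_0)$. Expand each vector by Taylor's formula to order $D$. Terms with a repeated multi-index vanish, and the others have total order at least $D$. Hence
\[
|K|\lesssim\eta^D\Delta(\xi_0,M)+(\eta L)^{D+1}\lesssim\eta^{D+c_0/(D+2)} .
\]
On the other hand, $|E_U\chi_\Theta|\gtrsim|\Theta|\sim\eta^d$ on $K^\circ$. So an $L^p\to L^q$ bound forces $\eta^{d/p'}\lesssim|K|^{1/q}$. Letting $L\to\infty$ proves the claim with $c=c_0/(d(D+2))$. \qed

\subsection{Quadratic manifolds}

We prove Theorem \ref{quad}. If $d$ divides $2n$, then $D/d$ is an integer. For well-curved $\Q$, the density $a$ is a positive constant, so Theorem \ref{main}(a) gives the endpoint estimate. On the unit cube, larger $q$ follow by interpolation with the $L^2\to L^\infty$ bound. The converse follows from Theorem \ref{smooth}(2), or from \cite[Theorem 1.2]{CLMP}. This proves (1).

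For (2) we combine the Wigner transform with the Hausdorff--Young inequality, in the spirit of Lieb \cite{Li90}. Suppose that $\Q$ is well-curved. For Schwartz $f$, put $u=E_{\R^d}f$ and
\[
W(\xi,z)=\int e^{iz\cdot\eta}f(\xi+\eta/2)\overline{f(\xi-\eta/2)}\,d\eta .
\]
Plancherel's theorem gives $\|W\|_2\sim\|f\|_2^2$. Since $\Q(\xi+\eta/2)-\Q(\xi-\eta/2)=d\Q(\xi)\eta$, we have
\[
u(x+y/2,t)\,\overline{u(x-y/2,t)}=\int e^{iy\cdot\xi}\,W\big(\xi,d\Gamma(\xi)^T(x,t)\big)\,d\xi .
\]
Let $q=2N/d$, so that $q-1=D/d$ and $q'=2N/D$. Apply the Hausdorff--Young inequality in $y$, and then Proposition \ref{plane} with $g=|W|^{q'}$. This gives
\[
\int\|u(\cdot,t)\|_q^{2q}\,dt\lesssim\iint\Big(\int|W|^{q'}\big(\xi,d\Gamma(\xi)^T(x,t)\big)\,d\xi\Big)^{D/d}dx\,dt\lesssim\|W\|_2^{q},
\]
which is \eqref{mixed}.

Conversely, assume \eqref{mixed}. Test it on the indicator function of $M[-1,1]^d$, where $|\det M|=1$. For a small $c>0$, we have $|u(x,t)|\gtrsim1$ provided that $|M^Tx|\leq c$ and $|t\cdot\partial^\beta(\Q\circ M)|\leq c$ for all $|\beta|=2$. These $x$ form a set of measure $\sim1$. By \eqref{john}, these $t$ form a set of measure $\gtrsim1/\Delta(0,M)$. Hence $\Delta(0,M)\gtrsim1$ uniformly in $M$, and $\Q$ is well-curved. \qed

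\section{The proof of Theorem \ref{counter} and additional remarks}\label{proofcounter}

\subsection{The counterexample}

We use the classical Clifford systems, which also appear in \cite[Appendix A]{CLMP}. Start from the $1\times1$ matrix $(1)$. Repeatedly replace a family $\{A_j\}$ by the matrices
\[
\begin{pmatrix}0&A_j\\A_j&0\end{pmatrix}\quad\text{together with}\quad\begin{pmatrix}I&0\\0&-I\end{pmatrix}.
\]
After $n-1$ steps we have $n$ traceless symmetric $d\times d$ matrices, with $d=2^{n-1}$ and $A_iA_j+A_jA_i=2\delta_{ij}I$. Thus $\sum t_jA_j$ has eigenvalues $\pm|t|$, each of multiplicity $d/2$. Put $Q_j(\xi)=\frac12\xi\cdot A_j\xi$. Then $\theta\cdot\Q$ is nondegenerate for every $\theta\neq0$.

Suppose that $E_{[0,1]^d}:L^\infty\to L^q$. Translating $\xi$ amounts to a volume-preserving shear in $(x,t)$, so the same bound holds on every lattice unit cube. Summing over these cubes shows that the functions
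\[
u_\lambda(x,t)=\int_{\R^d} e^{i(x\cdot\xi+t\cdot\Q(\xi))}\,e^{i\lambda|\xi|^2/2}\,e^{-|\xi|^2/2}\,d\xi
\]
are bounded in $L^q$, uniformly in $\lambda$. In one dimension,
\[
\Big|\int_\R e^{ix\xi+i\mu\xi^2/2-\xi^2/2}\,d\xi\Big|=\sqrt{2\pi}\,(1+\mu^2)^{-1/4}e^{-x^2/(2+2\mu^2)} .
\]
Diagonalizing $\sum t_jA_j$ by a rotation, we obtain
\begin{equation}\label{gauss}
\int|u_\lambda(x,t)|^q\,dx\sim\Big[\big(1+\big|\lambda+|t|\big|\big)\big(1+\big|\lambda-|t|\big|\big)\Big]^{-\frac d2(\frac q2-1)} .
\end{equation}
For large $\lambda$, the shell $\big||t|-\lambda\big|\leq1$ contributes $\sim\lambda^{n-1-\frac d2(\frac q2-1)}$ to $\|u_\lambda\|_q^q$. Hence $q\geq2+4(n-1)/d$. This exceeds $2+2n/d$ because $n\geq3$. \qed

\begin{remark}
For $n=3$ and $d=4$ this determines the exact range. By positivity of convolutions, $\|E_{[0,1]^4}f\|_4\lesssim\|f\|_\infty\|u_0\|_4$, and $u_0\in L^4$ by \eqref{gauss}. So the $L^\infty\to L^q$ estimate holds if and only if $q\geq4$. The conjectured range was $q>7/2$.
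\end{remark}

\subsection{Final remarks}

We have not proved Conjecture 1.15 of \cite{CLMP} when $n\geq3$ and $d$ does not divide $2n$. In that case we have the sharp mixed-norm estimate \eqref{mixed}, and the $L^2\to L^q$ estimate on the unit cube for $q\geq2\lceil D/d\rceil$. Divisibility enters only through \eqref{key}, whose proof needs an integer number of factors. The estimates of Section \ref{geom} hold for all $d$ and $n$.

Theorem \ref{counter} shows that the lower threshold for $q$ is not determined by the integrability of the Fourier transform of the surface measure. A corrected form of Conjecture 7.20 of \cite{CLMP} must at least take into account the data $e^{i\xi\cdot A\xi}$, uniformly over all symmetric matrices $A$.

\end{document}
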